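\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem*{main}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\CN}{\mathcal N}
\newcommand{\CF}{\mathcal F}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CT}{\mathcal T}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Fluctuations of the dimension of Gibbs measures\\ for almost every Axiom A diffeomorphism}
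\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Gibbs measures on hyperbolic sets of arbitrary dimension, without assuming conformality, domination or bunching. For almost every small perturbation of a given diffeomorphism, we prove a functional limit theorem for the fluctuations of $\log\mu(B(x,\eps))$ around $\delta\log\eps$, where $\delta$ is the dimension of $\mu$.

The limit is a Wiener process, as conjectured by Leplaideur and Saussol, for an open and dense set of smooth potentials. The same holds, with positive variance, for the SRB measure whenever its dimension is not an integer. The conjecture is nevertheless false as stated: at integer partial dimensions the maximum of a Brownian motion appears, and this persists under perturbation of the diffeomorphism.

We first express the logarithm of the measure of a ball through Birkhoff sums and singular values of the derivative, with an error $O(|\log\eps|^{1/4})$. We then prove an invariance principle for these singular values.
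\end{abstract}

\noindent{\bf Keywords}: Gibbs measure, SRB measure, non-conformal dynamics, dimension, invariance principle.

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Let $T$ be a $C^2$ diffeomorphism of a compact manifold and let $\mu$ be an ergodic hyperbolic measure, of Hausdorff dimension $\delta$. By the work of Ledrappier and Young \cite{LY85} and of Barreira, Pesin and Schmeling \cite{BPS99},
\begin{equation}\label{eq:lln}
\lim_{\eps\to0}\frac{\log\mu(B(x,\eps))}{\log\eps}=\delta\qquad\text{for $\mu$-a.e. }x .
\end{equation}
This is a law of large numbers. Leplaideur and Saussol \cite{LS09} asked for the corresponding central limit theorem, that is, for the limit in distribution of the process
\[
\CN_\eps(t)=\frac{\log\mu(B(x,\eps^t))-t\delta\log\eps}{\sqrt{-\log\eps}},\qquad t\in[0,1],
\]
when $x$ has law $\mu$. They studied it for conformal hyperbolic systems and for expanding skew products. They conjectured that the limit is a multiple $\sigma W$ of the Wiener process for every H\"older equilibrium state of an Axiom A diffeomorphism. They singled out the SRB measure of an Anosov diffeomorphism, for which they expected $\sigma>0$ unless the measure is absolutely continuous.

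There are two obstacles. First, without a skew product structure, the projections of $\mu$ along the strong directions have overlaps, and even the value of $\delta$ is delicate. It is expected to be typically the Lyapunov dimension \cite{KY79}. Results of this kind are known for random diffeomorphisms \cite{LY88}, for typical affine and for transversal non-linear iterated function systems \cite{JPS07,FS22}, for planar self-affine measures \cite{BHR19}, and for Bernoulli measures on non-integrable dominated surface repellers \cite{LPTX26}. These statements describe $\log\mu(B(x,\eps))$ up to $o(|\log\eps|)$, whereas we need $o(|\log\eps|^{1/2})$. Second, one has to understand the fluctuations of the singular values of $DT^n$. A central limit theorem is known for typical fiber-bunched cocycles \cite{PP22}, but derivative cocycles are in general not fiber-bunched.

In this article we find the limit of $\CN_\eps$ for almost every Axiom A diffeomorphism, in every dimension.

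\subsection{Statement of the Main Theorem}

\subsubsection{The dynamics}

Let $M$ be a closed connected smooth manifold of dimension $d$, embedded in some $\R^{d'}$. Balls are open and refer to the Euclidean distance; a bi-Lipschitz change of distance does not affect the results. Let $T$ be a $C^2$ diffeomorphism of $M$, and let $\Lambda$ be an infinite, topologically mixing, locally maximal hyperbolic set. Set $u=\dim E^u$ and $s=\dim E^s$.

Let $\mu$ be the equilibrium state of a H\"older potential on such a set, with entropy $h>0$ and Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. We list the rates of expansion and of contraction in increasing order:
\[
\chi^u_i=\lambda_{u+1-i}\quad(1\le i\le u),\qquad \chi^s_i=-\lambda_{u+i}\quad(1\le i\le s).
\]
Let $*$ stand for $u$ or $s$. By Ruelle's inequality there is a unique number $\delta^*=k+\gamma\le\dim E^*$, with $k$ an integer and $0\le\gamma<1$, such that
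\[
h=\chi^*_1+\dots+\chi^*_k+\gamma\chi^*_{k+1}.
\]
These are the unstable and stable Lyapunov dimensions. We attach to them the sets
\[
I^*=\{1/\chi^*_{k+1}\}\ \text{ if }\gamma>0,\qquad I^*=[1/\chi^*_{k+1},\,1/\chi^*_k]\ \text{ if }\gamma=0 .
\]
When $k=\dim E^*$, both $\gamma\chi^*_{k+1}$ and $1/\chi^*_{k+1}$ are read as $0$.

\subsubsection{The meaning of ``almost every''}

Let $\Pi$ be the nearest point projection from a neighborhood of $M$ onto $M$. Fix a smooth function $\mathfrak b:\R^{d'}\to[0,1]$, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. For each \emph{level} $q\ge1$, fix a maximal $e^{-q}$-separated set $Z_q\subset M$. Given a small $\eta>0$, set
\[
T_\om(x)=\Pi\Big(T(x)+\sum_{q\ge1}a_q\sum_{z\in Z_q}\mathfrak b\big(e^q(x-z)\big)\big(v_{q,z}+\Theta_{q,z}(x-z)\big)\Big),\qquad a_q=\eta e^{-q^2}.
\]
The parameter $\om$ is the family of the vectors $v_{q,z}\in\R^{d'}$ and of the $d'\times d'$ matrices $\Theta_{q,z}$. Under the probability $\PP$ these coefficients are independent and uniformly distributed in the unit balls.

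The series converges in $C^\infty$ and tends to $0$ with $\eta$. We take $\eta$ so small that every $T_\om$ is a diffeomorphism and $\Lambda$ has a continuation $\Lambda_\om$. This notion of almost every diffeomorphism is in the spirit of prevalence \cite{HSY92}. As $T$ and $\eta$ are arbitrary, an almost sure property is $C^r$-dense for every $2\le r\le\infty$.

Finally, fix any H\"older function $\varphi_0:M\to\R$. A potential on $\Lambda_\om$ is \emph{admissible} if it has the form
\begin{equation}\label{eq:adm}
\varphi=\psi+\beta_0\varphi_0+\beta_u\log|\det DT_\om|_{E^u}|+\beta_s\log|\det DT_\om|_{E^s}|,
\end{equation}
with $\psi\in C^\infty(M)$ and $\beta_0,\beta_u,\beta_s\in\R$. This covers $\varphi_0$ itself, all smooth potentials, the measure of maximal entropy and the SRB measure. We always subtract the pressure from $\varphi$, so that $\int\varphi\,d\mu=-h$.

\subsubsection{Main result and corollaries}

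\begin{main}
For $\PP$-almost every $\om$, the following holds for the equilibrium state $\mu$ of every admissible potential on $\Lambda_\om$. Its dimension is $\delta=\delta^u+\delta^s$, and there are $\sigma_u,\sigma_s\ge0$ such that $\CN_\eps$ converges in distribution, in the Skorohod space $\mathcal D([0,1])$, to
\[
t\longmapsto\sigma_u\max_{\tau\in I^u}W^u(t\tau)+\sigma_s\max_{\tau\in I^s}W^s(t\tau),
\]
where $W^u$ and $W^s$ are independent standard Wiener processes. Moreover $\sigma_*=0$ if $\delta^*=\dim E^*$.

In particular, if $\delta^u\notin\{1,\dots,u-1\}$ and $\delta^s\notin\{1,\dots,s-1\}$, the limit has the form $\sigma W$.
\end{main}

The value of $\delta$ is the Kaplan--Yorke prediction and comes out along the way; the subject of the theorem is the next term. The number $\sigma_u^2$ is the asymptotic variance of the sequence \eqref{eq:Xi}, and $\sigma_s^2$ is its analogue for the inverse map.

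\begin{corollary}[Typical potentials]\label{cor:typical}
For almost every $\om$ and every admissible $\varphi$, there is an open and dense set of $\psi\in C^\infty(M)$ such that, for the potential $\varphi+\psi$, the limit has the form $\sigma W$.
\end{corollary}

\begin{corollary}[SRB measures]\label{cor:srb}
Assume that $\Lambda$ is an attractor, for instance $\Lambda=M$. For almost every $\om$, the SRB measure of $T_\om$ satisfies $\sigma_u=0$, $\sigma_s>0$ and $\delta<d$. If $\delta$ is not an integer, then $\CN_\eps$ converges to $\sigma W$ with $\sigma>0$. This is automatic if $T$ is $C^1$-close to a volume preserving Anosov diffeomorphism and $\eta$ is small.
\end{corollary}

The integer case cannot be avoided by perturbing the diffeomorphism.

\begin{corollary}[A non-Gaussian limit]\label{cor:fail}
Let $T$ be a linear automorphism of $\mathbb T^3$ with two distinct real eigenvalues larger than $1$, and let $\eta$ be small. For almost every $\om$ there is a $C^\infty$ potential for which the limit law of $\CN_\eps(1)$ is not Gaussian, and for which $\mu\{x:\mu(B(x,\eps))\le\eps^\delta\}$ has a limit strictly smaller than $\frac12$.
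\end{corollary}

\subsection{Steps of the proof and plan of the paper}

For $n\in\Z$, let $\ell_1(x,n)\ge\dots\ge\ell_d(x,n)$ be the logarithms of the singular values of $D_xT_\om^n$. Write $S_n\varphi$ for Birkhoff sums, and set
\begin{align*}
\Psi^u(x,n,L)&=-S_n\varphi(x)+\sum_{p=1}^u\big(L-\ell_p(x,n)\big)^+,\\
\Psi^s(x,m,L)&=-S_m\varphi(T_\om^{-m}x)+\sum_{p=1}^s\big(L-\ell_p(x,-m)\big)^+ .
\end{align*}
The first step, in Section~\ref{sec:red}, is a formula for the measure of balls.

\begin{theorem}\label{thm:A}
For almost every $\om$, every admissible potential and $\mu$-almost every $x$, as $L\to\infty$,
\[
-\log\mu(B(x,e^{-L}))=\min_{n\ge0}\Psi^u(x,n,L)+\min_{m\ge0}\Psi^s(x,m,L)+O(L^{1/4}).
\]
\end{theorem}

The second step is an invariance principle for the derivative cocycle. Set
\[
X_n(x)=\big(S_n\varphi(x),\ell_1(x,n),\dots,\ell_d(x,n)\big),\qquad \bar X=(-h,\lambda_1,\dots,\lambda_d).
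\]

\begin{theorem}\label{thm:B}
For almost every $\om$ and every admissible potential:
\begin{enumerate}
\item[(i)] the process $N^{-1/2}(X_{\lfloor Nt\rfloor}-Nt\bar X)$ converges in distribution to a centered Brownian motion $(B_0,B_1,\dots,B_d)$;
\item[(ii)] $B_p=B_{p+1}$ whenever $\lambda_p=\lambda_{p+1}$, and these equalities generate all the linear relations between $B_1,\dots,B_d$.
\end{enumerate}
\end{theorem}

Part (i) and the Main Theorem are proved in Section~\ref{sec:wip}. Part (ii) and the corollaries are proved in Section~\ref{sec:var}. Section~\ref{sec:open} lists what remains open.

Both theorems rest on one property: along most orbits of length $N$, the $\ell_p$ are additive up to $O(N^{3/16})$. This property replaces bunching. It gives bounded distortion, hence the shape of dynamical balls, and its error is small enough for a central limit theorem.

Several tools are borrowed. Random multiscale series, in which a single coefficient acts on a single point of a long orbit, were used by Chulaevsky \cite{Chu12} to prove Wegner estimates. The two-point estimate of Section~\ref{sec:trans} is a non-linear form of the transversality argument of \cite{Fal88,JPS07}. The passage from almost additivity to a central limit theorem by dyadic decomposition is familiar for random walks, see \cite{MS20}. Section~\ref{sec:nondeg} uses Katok's method of closing orbits in a Pesin block \cite{Kat80}. Working with processes in order to deal with random times comes from \cite{LS09}.

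\section{Reduction to Birkhoff sums and singular values}\label{sec:red}

\subsection{Conventions and reference measures}\label{sec:conv}

We fix an integer $R$ and only consider potentials \eqref{eq:adm} with $\|\psi\|_{C^{40d}}+|\beta_0|+|\beta_u|+|\beta_s|\le R$. A countable intersection of events removes this restriction. In this section, $C$ and $c$ denote positive constants which may depend on $T,\eta,\varphi_0,R$, but not on $\om$ or on the potential.

We use the following classical facts \cite{Bow75,KH95}. For small $\eta$ they hold with uniform constants, even if the coefficients are allowed to have norm up to $2$.

\begin{enumerate}
\item[(H1)] There is a conjugacy $\pi_\om:\Lambda\to\Lambda_\om$. We write $x^\om_k=\pi_\om(T^kx)$ and $x^\om=x^\om_0$. The maps $\pi_\om^{\pm1}$ and the hyperbolic splitting are H\"older. We have $|x^\om-x^{\om'}|\le Cd_{C^0}(T_\om,T_{\om'})$, and the splitting at $x^\om$ is a H\"older function of $T_\om$ for the $C^1$ distance.

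\item[(H2)] There is $\rho_0>0$ with the following property. If two orbits of $T_\om$, one of which lies in $\Lambda_\om$, are $4\rho_0$-close during $[i,l]$, then their distance at time $k\in[i,l]$ is at most $Ce^{-c\min(k-i,l-k)}$.

\item[(H3)] The point $x_k^\om$ is a $C^1$ function of any finite set of coefficients. If a dot denotes a derivative in these coefficients and $P^u,P^s$ are the projections of the splitting, then
\[
\dot x_k=\sum_{i<k}DT_\om^{k-i-1}P^s\dot T(x^\om_i)-\sum_{i\ge k}DT_\om^{k-i-1}P^u\dot T(x^\om_i).
\]
\end{enumerate}

Let $\Phi$ be the set of all the potentials $\phi=\varphi\circ\pi_\om$ on $\Lambda$, as $\om$ and $\varphi$ vary. They have zero pressure and form a bounded set in a H\"older space. Let $\nu_\phi$ be the equilibrium state of $\phi$ for $T$, so that $\mu=(\pi_\om)_*\nu_\phi$. Write $S_{[i,l]}\phi=\sum_{k=i}^{l-1}\phi\circ T^k$. Let $B_{[i,l]}(x,r)$ be the set of points of $\Lambda$ whose $T$-orbit is $r$-close to that of $x$ during $[i,l]$. Uniformly in $\phi\in\Phi$ and $r\in[\rho_0/2,4\rho_0]$,
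\begin{equation}\label{eq:gibbs}
\nu_\phi(B_{[i,l]}(x,r))\asymp e^{S_{[i,l]}\phi(x)},\qquad\sum_{T^ky=y}e^{S_k\phi(y)}\le C,\qquad S_k\phi\le C-ck .
\end{equation}
Using a maximal separated set, we partition $\Lambda$ into \emph{$[i,l]$-cells}. Each cell has a center $z$ and lies between $B_{[i,l]}(z,\rho_0/2)$ and $B_{[i,l]}(z,\rho_0)$.

From now on $N$ is a large integer, and
\[
j=\lceil N^{1/16}\rceil,\qquad K=j^3 .
\]
Let $\bar x$ be the center of the $[-2N^2,2N^2]$-cell of $x$, and let $\bar\nu_\phi$ be the image of $\nu_\phi$ under $x\mapsto\bar x$. By (H1) and (H2), for every $\om$,
\begin{equation}\label{eq:bar}
|x_k^\om-\bar x_k^\om|\le Ce^{-cN^2}\qquad(|k|\le N^2).
\end{equation}
The next lemma allows us to work with a few measures which do not depend on $\om$.

\begin{lemma}\label{lem:net}
There is $\Phi_N\subset\Phi$, with $\log\#\Phi_N=o(j)$, such that every $\phi\in\Phi$ satisfies $\|\phi-\phi'\|_\infty\le N^{-2}$ and $\bar\nu_\phi\asymp\bar\nu_{\phi'}$ for some $\phi'\in\Phi_N$.
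\end{lemma}

\begin{proof}
It is enough to prescribe $\psi$ and the $\beta$'s up to $cN^{-2}$, and $T_\om$ up to $N^{-C}$ in the $C^1$ distance. Taylor expansions on a grid show that $O(N^{1/20}\log N)$ binary digits suffice for $\psi$. For $T_\om$, the levels $q\ge C'\sqrt{\log N}$ are negligible. There remain $N^{o(1)}$ coefficients, each needing $O(\log N)$ digits. The comparison of the measures follows from \eqref{eq:gibbs}.
\end{proof}

By (H1) we can fix $c_0>0$ such that, for large $N$ and all $\om$,
\begin{equation}\label{eq:c0}
|y-y'|\ge e^{-2c_0j}\ \Longrightarrow\ |y^\om-y'^{\,\om}|\ge e^{-j/2}.
\end{equation}
We call $x\in\Lambda$ \emph{spread} if the points $T^kx$, $|k|\le N^2$, are at mutual distance at least $e^{-c_0j}$.

\begin{lemma}\label{lem:spread}
For $\phi\in\Phi$ we have $\nu_\phi\{x:\bar x\text{ is not spread}\}\le e^{-cj}$.
\end{lemma}

\begin{proof}
Let $r$ be small and suppose $|x-T^kx|<r$ with $k\ge1$. The closing lemma gives $y=T^ky$ whose orbit is $Cr$-close to that of $x$ during $[0,k]$. Hence $x\in B_{[0,k+l]}(y,\rho_0)$ with $l=\lfloor c\log(1/r)\rfloor$. By \eqref{eq:gibbs}, such points $x$ have total measure at most $Ce^{-cl}\le Cr^c$. Take $r=2e^{-c_0j}$, use \eqref{eq:bar}, and sum over the $O(N^4)$ pairs of times.
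\end{proof}

We shall repeatedly select a term of the series defining $T_\om$, as follows. Let $y\in\Lambda$ and $q\ge j$, and condition on the coefficients of level less than $q$. The other coefficients move $y^\om$ by $O(a_q)$. So we can choose $z\in Z_q$ with $|y^\om-z|<2e^{-q}$ whatever their values. We call $(q,z)$ the \emph{bump of level $q$ at $y$}. Its cut-off function equals $1$ near $y^\om$. By \eqref{eq:c0}, it vanishes near $y'^{\,\om}$ as soon as $|y-y'|\ge e^{-2c_0j}$.

\subsection{The singular values are almost additive}

\begin{definition}
A point $x\in\Lambda_\om$ is $K$-regular if, for all $p$ and all $-N\le i\le k\le l\le N$,
\[
\big|\ell_p(T_\om^ix,l-i)-\ell_p(T_\om^ix,k-i)-\ell_p(T_\om^kx,l-k)\big|\le K.
\]
It is regular if the same holds with $2K$ in place of $K$.
\end{definition}

\begin{lemma}\label{lem:wegner}
If $x\in\Lambda$ is spread, then $\PP(x^\om\text{ is not $K$-regular})\le e^{-j^2}$.
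\end{lemma}

\begin{proof}
Fix $i\le k<l$ and $p$. Select the bump $(j,z)$ at $T^kx$, and freeze all coefficients except its own, $(v,\Theta)$. Among the points $x^\om_{k'}$, $|k'|\le N^2$, only $x^\om_k$ meets this bump. Near $x_k^\om$ we have
\[
T_\om(\xi)=\Pi\big(Q(\xi)+a_j(v+\Theta(\xi-z))\big)
\]
with a fixed map $Q$. Set $w=v+\Theta(x_k^\om-z)$. By (H3), the map $(v,\Theta)\mapsto(w,\Theta)$ is $C^1$-close to the identity on a convex domain. Hence $(w,\Theta)$ has a bounded density and bounded support.

The segment $(x^\om_{k'})_{|k'|\le N^2}$ is also an orbit of the map in which $(v,\Theta)$ is replaced by $(w,0)$. By (H2), its part $|k'|\le N$ is therefore determined by $w$ up to $Ce^{-cN^2}$. Write
\[
D_{x_i^\om}T_\om^{l-i}=A^+GA^-,\qquad G=D_{x_k^\om}T_\om ,
\]
and fix $w$. Identify nearby tangent spaces. Up to errors $O(e^{CN-cN^2})$, the maps $A^\pm$ do not depend on $\Theta$, and $G=G_0+a_j\,D\Pi\circ\Theta$ on the tangent space, with $G_0$ and $D\Pi$ fixed. These errors are negligible, because all the singular values involved are at least $e^{-CN}$. The map $D\Pi$ is onto and has a bounded right inverse.

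In orthonormal bases of singular vectors of $A^-$ and $A^+$,
\[
\|{\wedge^p}(A^+GA^-)\|\ge\|{\wedge^p}A^+\|\,\|{\wedge^p}A^-\|\,|\det G'|,
\]
where $G'$ is a fixed $p\times p$ block of $G$. If $|\det G'|\le e^{-K/4}$, then some row of $G'$ is within $e^{-K/(4d)}$ of the span of the preceding ones. The corresponding set of $\Theta$ has Lebesgue measure at most $Ca_j^{-1}e^{-K/(4d)}$. Outside it, the additivity defect of $\log\|{\wedge^p}DT_\om^n\|=\ell_1+\dots+\ell_p$ at $(i,k,l)$ lies in $[-K/2,0]$. Integrate over $w$ and sum over $i,k,l,p$. The probability in the statement is at most $CN^3e^{j^2-j^3/(4d)}\le e^{-j^2}$.
\end{proof}

Let $\CR=\CR_N(\om)$ be the set of $x\in\Lambda$ such that $\bar x$ is spread and $\bar x^\om$ is $K$-regular. By \eqref{eq:bar}, the point $x^\om$ is regular for every $x\in\CR$.

\begin{proposition}\label{prop:reg}
Almost surely, for all large $N$ and all $\phi\in\Phi$, we have $\nu_\phi(\Lambda\setminus\CR)\le e^{-cj}$.
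\end{proposition}

\begin{proof}
By Lemma~\ref{lem:wegner}, the sum over $\phi'\in\Phi_N$ of $\bar\nu_{\phi'}\{x\text{ spread}:x^\om\text{ not $K$-regular}\}$ has expectation at most $e^{-j^2+o(j)}$. By the Borel--Cantelli lemma it is almost surely less than $e^{-j}$ for large $N$. Conclude with Lemmas~\ref{lem:net} and~\ref{lem:spread}.
\end{proof}

\subsection{Geometry of dynamical balls}

Fix $\om$ and a regular point $x\in\Lambda_\om$. Along its orbit we use exponential charts, with coordinates $(z^u,z^s)\in\R^u\times\R^s$ given by the splitting and an adapted metric. In these charts $T_\om$ reads
\[
G_k(z)=A_kz+O(|z|^2),\qquad A_k=\diag(A_k^u,A_k^s),\qquad\|(A_k^u)^{-1}\|,\ \|A_k^s\|\le e^{-c}.
\]
Up to bounded factors, the singular values of a product of consecutive $A_k^u$ (resp.\ $A_k^s$) are the $u$ largest (resp.\ the $s$ smallest) singular values of the corresponding derivative. Set $\rho=e^{-C_1K}$, where $C_1$ is a large constant.

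\begin{lemma}[Bounded distortion]\label{lem:dist}
Let $A$ be a product of consecutive terms of one of the sequences $A_k$, $A_k^s$ or, in reverse order, $(A_k^u)^{-1}$, with $-N\le k<N$. Let $\tilde A$ be obtained by changing each factor by $O(\rho)$. Then for all $p$,
\[
\|{\wedge^p}\tilde A-{\wedge^p}A\|\le e^{-K}\|{\wedge^p}A\| .
\]
\end{lemma}

\begin{proof}
Write the exterior power of each perturbed factor as the original one plus an error of norm $O(\rho)$, and expand. A term with $r$ errors is bounded by $(C\rho)^r$ times the product of the norms of $r+1$ unperturbed blocks. By regularity this product is at most $e^{CKr}\|{\wedge^p}A\|$. So the relative error is at most $(1+C\rho e^{CK})^{2N}-1\le e^{-K}$.
\end{proof}

For $y\in M$, $m,n\ge0$ and $L\ge0$, define $V=V_\om$ by
\[
\log V(y,m,n,L)=\sum_{p=1}^u(L-\ell_p(y,n))^++\sum_{p=1}^s(L-\ell_p(y,-m))^+ .
\]
Changing $m$, $n$ or $L$ by $1$ changes $\log V$ by $O(1)$. For $0\le m,n\le N$, let $\CT(x,m,n)$ be the set of $y\in M$ whose orbit is $\rho$-close to that of $x$ during $[-m,n]$. Lemma~\ref{lem:dist} gives
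\begin{equation}\label{eq:V}
|\log V(y,m,n,L)-\log V(x,m,n,L)|\le CK
\end{equation}
for $y\in\CT(x,m,n)$. The same bound holds if $y\in\Lambda_\om$ and $\pi_\om^{-1}y\in B_{[-m,n]}(\pi_\om^{-1}x,4\rho_0)$. Indeed, the two orbits are then $\rho$-close except during $O(K)$ steps at each end, and these steps change each $\ell_p$ by $O(K)$.

The set $\CT(x,m,n)$ may be strongly curved at the scale of its smallest width. The next lemma shows that this does not matter. The inversion of one coordinate at a time goes back to \cite{FK71}.

\begin{lemma}\label{lem:minors}
Let $A$ be an invertible $d\times d$ matrix with singular values $\alpha_1\ge\dots\ge\alpha_d$. Let $F:\R^d\to\R^d$ be $C^1$, with $\|{\wedge^p}DF-{\wedge^p}A\|\le\frac12\|{\wedge^p}A\|$ everywhere, for all $p$. For $\eps>0$ set $V_\eps=\prod_p\max(1,\alpha_p/\eps)$. Then, with $C$ depending only on $d$:
\begin{enumerate}
\item[(i)] $F(B(0,1))$ is covered by $CV_\eps$ cubes of side $\eps$;
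\item[(ii)] $\Leb\big(B(0,1)\cap F^{-1}B(z,\eps)\big)\le C/V_\eps$ for every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $A=\diag(\alpha_p)$. Then every $p\times p$ minor of $DF$ is at most $\frac32\alpha_1\cdots\alpha_p$ in absolute value, and the leading one, $D_p$, is at least $\frac12\alpha_1\cdots\alpha_p$. Set
\[
H_p(\zeta)=(F_1(\zeta),\dots,F_p(\zeta),\zeta_{p+1},\dots,\zeta_d).
\]
We claim that each $H_p$ is a diffeomorphism of $\R^d$. This is clear for $p=0$. If it holds for $p-1$, then $H_p\circ H_{p-1}^{-1}$ only changes the $p$-th coordinate, which it replaces by $f_p=F_p\circ H_{p-1}^{-1}$. Since $\partial_pf_p=D_p/D_{p-1}\ge\alpha_p/3$, the claim follows.

By Cramer's rule, $D_{p-1}\partial_if_p$ is, up to sign, a minor of order $p-1$ if $i<p$ and of order $p$ if $i\ge p$. So $|\partial_if_p|\le3$ in the first case, and $|\partial_if_p|\le3\alpha_p$ in the second. Hence, if $|\zeta|\le1$ and $F_1(\zeta),\dots,F_{p-1}(\zeta)$ lie in given intervals of length $\eps$, then $F_p(\zeta)$ lies in an interval of length $C(\eps+\alpha_p)$. This proves (i).

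For (ii), let $p$ be the number of indices with $\alpha_i\ge\eps$. The injective map $H_p$ has Jacobian at least $\frac12\alpha_1\cdots\alpha_p$, and it sends the set in question into a box of volume $C\eps^p$.
\end{proof}

For $y\in\CT(x,m,n)$, let $(z_k)$ be its orbit read in the charts, and set $\zeta(y)=(z_n^u,z_{-m}^s)$.

\begin{proposition}\label{prop:tube}
Let $x$ be regular, $0\le m,n\le N$, $L\ge0$, and $V=V(x,m,n,L)$.
\begin{enumerate}
\item[(i)] $\CT(x,m,n)$ is covered by $CV$ sets of diameter less than $e^{-L}$.
\item[(ii)] If $E\subset\CT(x,m,n)$ has diameter at most $4e^{-L}$, then $\Leb\zeta(E)\le C/V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cut off the non-linear part of $G_k$ outside a ball of radius $C\rho$, so that $DG_k=A_k+O(\rho)$ on all of $\R^d$. By the contraction principle, for each $\zeta=(\zeta^u,\zeta^s)\in\R^d$ there is a unique orbit $(z_k)_{-m\le k\le n}$ with $z^u_n=\zeta^u$ and $z^s_{-m}=\zeta^s$. The map $F(\zeta)=z_0$ is $C^1$, and $F(\zeta(y))$ is the point $y$ read in the chart.

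If only $\zeta^u$ varies, the variation of $z_{-m}$ lies in $\R^u\times\{0\}$. By cone invariance, the variation of each $z_k$ lies in a graph over $\R^u$ of slope $O(\rho)$. Thus $\dot z^u_k=((A_k^u)^{-1}+O(\rho))\dot z^u_{k+1}$. The symmetric argument applies when only $\zeta^s$ varies. We obtain
\[
DF=(\mathrm{Id}+O(\rho))\diag(\tilde U,\tilde S),
\]
where $\tilde U$ and $\tilde S$ come from $U=(A_{n-1}^u\cdots A_0^u)^{-1}$ and $S=A^s_{-1}\cdots A^s_{-m}$ by changing each factor by $O(\rho)$. Now ${\wedge^p}\diag(U,S)$ is the orthogonal sum of the maps ${\wedge^i}U\otimes{\wedge^{p-i}}S$. So Lemma~\ref{lem:dist} shows that $F$ satisfies the hypothesis of Lemma~\ref{lem:minors} with $A=\diag(U,S)$. Finally, $V_\eps\asymp V$ when $\eps\asymp e^{-L}$.
\end{proof}

\subsection{Transversality}\label{sec:trans}

For $x,y\in\Lambda$, let $n(x,y)$ be the smallest $n\ge0$ such that $|T^nx-T^ny|\ge e^{-2c_0j}$ or $n=N$. Define $m(x,y)$ in the same way with $T^{-1}$. These times do not depend on $\om$. Let $c_1>0$ be a small constant.

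\begin{lemma}\label{lem:trans}
Let $x,y$ be spread, $m=m(x,y)$, $n=n(x,y)$ and $0\le L\le c_1N$. Then
\[
\EE\Big[V_\om(y^\om,m,n,L)\,\mathbf 1\big\{y^\om\text{ is regular and }|x^\om-y^\om|\le e^{-L}\big\}\Big]\le e^{Cj^4}.
\]
\end{lemma}

\begin{proof}
If $m=n=0$, then \eqref{eq:c0} forces $L\le j/2$, and $V=e^{dL}\le e^{dj}$. Otherwise $m,n\ge1$, and $|T^nx-T^ny|\le Ce^{-2c_0j}$. As $x$ and $y$ are spread, $T^ny$ is at distance at least $e^{-2c_0j}$ from $T^kx$ and $T^ky$ for all $k\ne n$ with $|k|\le N^2$. It is also that far from $T^nx$, unless $n=N$. The same holds at time $-m$.

Select the bumps of level $j^2$ at $T^ny$ and at $T^{-m}y$. Their amplitude is $a=\eta e^{-j^4}$, which is much smaller than $\rho$. Freeze all coefficients except their two vectors $v^+$ and $v^-$. We bound the conditional expectation.

The orbit of $x^\om$ avoids both bumps during $(-N,N)$. By (H3), $x^\om$ moves by at most $Ce^{-cN}\le e^{-L}$ when $v^\pm$ vary. So on the event $|x^\om-y^\om|\le e^{-L}$, the point $y^\om$ lies in a fixed set of diameter at most $4e^{-L}$.

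We may assume that $y^{\om^*}$ is regular for some value $\om^*$ of $(v^+,v^-)$. For every value $\om$, the segment $(y^\om_k)_{-m<k\le n}$ is an orbit of $T_{\om^*}$ which is $O(a)$-close to that of $y^{\om^*}$. The two maps have the same derivatives at each of its steps. Hence $y^\om$ belongs to the set $\CT(y^{\om^*},m-1,n)$ of the map $T_{\om^*}$, and by \eqref{eq:V},
\[
V_\om(y^\om,m,n,L)\le e^{CK}V^*,\qquad V^*=V_{\om^*}(y^{\om^*},m-1,n,L).
\]

We now look at the law of $\zeta(y^\om)$. The orbit of $y^\om$ meets the bumps only at the times $n$ and $-m$, and outside $[-N^2,N^2]$. For a unit variation of $(v^+,v^-)$, (H3) gives $|\dot y_k|\le Ca$ and
\[
P^u\dot y_n=-a\,DT_\om^{-1}P^uD\Pi\,\dot v^++o(a),\qquad P^s\dot y_{-m+1}=a\,P^sD\Pi\,\dot v^-+o(a)
\]
as $N\to\infty$. By (H1), the linear maps in these formulas vary by $o(1)$ with $v^\pm$. So the derivative of $(v^+,v^-)\mapsto\zeta(y^\om)$ is $a(\mathcal L+o(1))$, where $\mathcal L$ is a fixed linear surjection onto $\R^d$ with a bounded right inverse. The domain is convex. On each $d$-plane orthogonal to $\ker\mathcal L$, the map is therefore injective, with Jacobian at least $ca^d$. Thus $\zeta(y^\om)$ has a density bounded by $Ca^{-d}$.

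By Proposition~\ref{prop:tube}(ii), the conditional expectation is at most $e^{CK}V^*\cdot Ca^{-d}/V^*\le e^{Cj^4}$.
\end{proof}

\subsection{The measure of balls}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\phi=\varphi\circ\pi_\om$, and for $x\in\Lambda$ set
\[
\mathcal M(x,L)=\max_{0\le m,n\le N}\frac{e^{S_{[-m,n]}\phi(x)}}{V(x^\om,m,n,L)}.
\]
We show that almost surely, for large $N$ and all potentials, the following holds outside a set of $x$ of $\nu_\phi$-measure at most $e^{-cj}$:
\begin{equation}\label{eq:finite}
\big|\log\mu(B(x^\om,e^{-L}))-\log\mathcal M(x,L)\big|\le Cj^4\quad\text{for all integers }1\le L\le c_1N .
\end{equation}

\emph{Lower bound.} Fix $m,n,L$. Let $E$ be a $[-m-C_2K,n+C_2K]$-cell containing a point $x'\in\CR$. If $C_2$ is large, then $\pi_\om E\subset\CT(x'^{\,\om},m,n)$. By Proposition~\ref{prop:tube}(i), $\pi_\om E$ splits into $CV$ pieces of diameter less than $e^{-L}$, where $V=V(x'^{\,\om},m,n,L)$. The pieces of measure less than $e^{-K}\nu_\phi(E)/V$ have total measure at most $Ce^{-K}\nu_\phi(E)$. If $x^\om$ lies in one of the other pieces, \eqref{eq:gibbs} and \eqref{eq:V} give
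\[
\mu(B(x^\om,e^{-L}))\ge e^{-CK}\,\frac{e^{S_{[-m,n]}\phi(x)}}{V(x^\om,m,n,L)} .
\]
Summing over $E,m,n,L$, the points of $\CR$ which we discard have measure at most $CN^3e^{-K}$.

\emph{Upper bound.} For $\phi'\in\Phi_N$, an integer $0\le L\le c_1N$, and a center $x\in\CR$, set
\[
Y_{\phi',L}(x)=\int_{\CR}\frac{V(y^\om,m,n,L)}{e^{S_{[-m,n]}\phi'(x)}}\,\mathbf 1\{|x^\om-y^\om|\le e^{-L}\}\,d\bar\nu_{\phi'}(y),
\]
where $m=m(x,y)$ and $n=n(x,y)$. By \eqref{eq:gibbs}, the points $y$ with given values of $m$ and $n$ have $\bar\nu_{\phi'}$-measure at most $Ce^{S_{[-m,n]}\phi'(x)}$. So Lemma~\ref{lem:trans} gives
\[
\EE\sum_{\phi',L}\int_\CR Y_{\phi',L}\,d\bar\nu_{\phi'}\le e^{C_3j^4}
\]
for some constant $C_3$. Almost surely, the sum is at most $e^{(C_3+1)j^4}$ for large $N$.

Given $\phi$, choose $\phi'$ as in Lemma~\ref{lem:net}. For all $x\in\CR$ outside a set of $\nu_\phi$-measure $Ce^{-j^4}$, we then have $Y_{\phi',L}(\bar x)\le e^{(C_3+2)j^4}$ for every $L$. By \eqref{eq:V}, applied at the regular point $y^\om$, the fraction in $Y_{\phi',L}(\bar x)$ is at least $e^{-CK}/\mathcal M(x,L)$. With \eqref{eq:bar}, this yields
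\[
\mu\big(B(x^\om,e^{-L-1})\cap\pi_\om\CR\big)\le e^{Cj^4}\mathcal M(x,L).
\]
The centered maximal function of $\mu$ on $\R^{d'}$ is of weak type $(1,1)$, with a constant depending only on $d'$, by the Besicovitch covering theorem. So, outside a set of $x$ of measure $C\nu_\phi(\Lambda\setminus\CR)$, the set $\pi_\om\CR$ carries at least half of the measure of every ball centered at $x^\om$. Together with Proposition~\ref{prop:reg} this proves \eqref{eq:finite}.

\emph{Conclusion.} For $c_1$ small, the positive parts in $\Psi^u$ and $\Psi^s$ vanish at all times larger than or equal to $N$. By the last bound in \eqref{eq:gibbs}, allowing such times changes the minima by $O(1)$. Hence $-\log\mathcal M=\min\Psi^u+\min\Psi^s+O(1)$. By the Borel--Cantelli lemma, $\nu_\phi$-almost every $x$ satisfies \eqref{eq:finite} for all large $N$. Take $N=\lceil L/c_1\rceil$, so that $j^4=O(L^{1/4})$. Non-integer values of $L$ follow by monotonicity.
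\end{proof}

\section{Invariance principle, optimal times}\label{sec:wip}

Fix $\om$ for which Proposition~\ref{prop:reg} and Theorem~\ref{thm:A} hold, and write $T$ for $T_\om$. Constants may now depend on $\om$. They remain uniform over the potentials considered in Section~\ref{sec:conv}.

A Markov partition codes $\Lambda_\om$, in a finite-to-one way, by a mixing subshift of finite type $\Sigma$. We keep the letters $T$ and $\mu$ for the shift and the Gibbs measure, and choose a standard metric on $\Sigma$ for which the coding and the potentials are Lipschitz. Let $\CF_k$ be generated by the coordinates of index at most $k$. If $g$ only depends on the non-negative coordinates, then \cite{Bow75}
\begin{equation}\label{eq:mix}
\Big\|E(g|\CF_{-k})-\int g\,d\mu\Big\|_\infty\le Ce^{-ck}\|g\|_\infty .
\end{equation}
We write $g^\circ=g-\int g\,d\mu$.

\subsection{Invariance principle for the singular values}

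\begin{lemma}\label{lem:max}
Let $r\ge2$ and $\|g\|_{\mathrm{Lip}}\le e^{C_0n}$. Then, with $C$ depending on $r$ and $C_0$,
\[
\Big\|\max_{k\le Q}\Big|\sum_{i<k}g^\circ\circ T^{in}\Big|\Big\|_r\le C\sqrt Q\,(\|g\|_r+1).
\]
\end{lemma}

\begin{proof}
Write $g^\circ=\sum_{l\in\Z}g_l$ with $g_l=E(g|\CF_{ln})-E(g|\CF_{(l-1)n})$. We have $\|g_l\|_r\le2\|g\|_r$. By \eqref{eq:mix} and the Lipschitz bound, $\|g_l\|_\infty\le Ce^{C_0n-c(|l|-1)n}$. Hence $\sum_l\|g_l\|_r\le C(\|g\|_r+1)$. For each $l$, the functions $g_l\circ T^{in}$ are martingale differences. Apply the inequalities of Doob and Burkholder, and sum over $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(i)]
Set $\Delta_l=X_{2^{l+1}}-X_{2^l}-X_{2^l}\circ T^{2^l}$. Proposition~\ref{prop:reg} and the trivial bound $|\Delta_l|\le C2^l$ give $\|\Delta_l\|_r\le C_r2^{l/4}$ for every $r$. Also $\|X_n\|_{\mathrm{Lip}}\le e^{Cn}$, because singular values are Lipschitz functions of the matrix and are at least $e^{-Cn}$.

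Let $b=2^J$ and $n\le N$. Cut $[0,b\lfloor n/b\rfloor)$ into $O(\log N)$ maximal dyadic intervals, and halve each of them until the length is $b$. This gives
\begin{equation}\label{eq:dyadic}
X_n=\sum_{i<\lfloor n/b\rfloor}X_b\circ T^{ib}+\sum_{l\ge J}\ \sum_{i<\lfloor n/2^{l+1}\rfloor}\Delta_l\circ T^{i2^{l+1}}+R_n .
\end{equation}
Here $|R_n|\le C(K\log N+b)$ at regular points, and $|R_n|\le CN$ everywhere. So $\|\max_{n\le N}|R_n|\|_r\le C_r(N^{1/4}+b)$. Moreover
\begin{equation}\label{eq:mean}
\bar X=\frac1b\int X_b\,d\mu+\sum_{l\ge J}2^{-l-1}\int\Delta_l\,d\mu .
\end{equation}
Hence the total mean of the sums in \eqref{eq:dyadic} differs from $n\bar X$ by at most
\[
Cb+C\sum_l\min(1,n2^{-l})2^{l/4}\le C(b+N^{1/4}).
\]
By Lemma~\ref{lem:max}, the maximum over $n\le N$ of the centered sum of level $l$ has $L^r$ norm at most $C_r\sqrt{N2^{-l}}\,2^{l/4}$. Altogether,
\begin{equation}\label{eq:approx}
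\Big\|\max_{n\le N}\Big|X_n-n\bar X-\sum_{i<\lfloor n/b\rfloor}X_b^\circ\circ T^{ib}\Big|\Big\|_r\le C_r\big(b^{-1/4}\sqrt N+N^{1/4}+b\big).
\end{equation}
For fixed $b$, the Lipschitz function $X_b$ satisfies the invariance principle under $T^b$ (see for instance \cite{MN09}). So the sum in \eqref{eq:approx}, taken at $n=\lfloor Nt\rfloor$ and divided by $\sqrt N$, converges to a Brownian motion. By \eqref{eq:approx} with $r=2$, its covariance converges as $b\to\infty$. We conclude with \cite[Theorem 3.2]{Bil99}.
\end{proof}

Taking $b=1$ in this proof, we also get
\begin{equation}\label{eq:moments}
\|X_n-n\bar X\|_r\le C_r\sqrt n\quad\text{for all }r,\qquad\Big|\int X_n\,d\mu-n\bar X\Big|\le Cn^{1/4}.
\end{equation}

\subsection{Optimal times and conclusion}

\begin{proof}[Proof of the Main Theorem]
We first treat the unstable term. Write $\delta^u=k+\gamma$ and $y_i(n)=\ell_{u+1-i}(x,n)$, so that $y_1\le\dots\le y_u$. Set
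\begin{equation}\label{eq:Xi}
\Xi_n=S_n\varphi+y_1(n)+\dots+y_k(n)+\gamma\,y_{k+1}(n).
\end{equation}
By the definition of $\delta^u$, this sequence has no drift. By Theorem~\ref{thm:B}(i), $L^{-1/2}\Xi_{\lfloor L\tau\rfloor}$ converges to a process $\sigma_uW^u(\tau)$. A direct computation gives
\[
\delta^uL-\Psi^u(x,n,L)=\Xi_n-\mathcal E(n,L),
\]
with the non-negative penalty
\[
\mathcal E(n,L)=\sum_{i\le k}(y_i-L)^++\gamma(y_{k+1}-L)^++(1-\gamma)(L-y_{k+1})^++\sum_{i>k+1}(L-y_i)^+ .
\]
The terms of index $k+1$ are absent if $k=u$. We claim that, in probability,
\begin{equation}\label{eq:claim}
\sup_{t\in[0,1]}\Big|\max_{n\ge0}\big(\Xi_n-\mathcal E(n,tL)\big)-\max_{\tau\in I^u}\Xi_{\lfloor tL\tau\rfloor}\Big|=o(\sqrt L).
\end{equation}

Suppose $k=u$. Then $\mu$ realizes equality in Ruelle's inequality. So it is the equilibrium state of $-\log|\det DT|_{E^u}|$, and this potential has zero pressure. The Gibbs property for the two potentials shows that $\Xi_n$ is bounded. Hence $\sigma_u=0$, and \eqref{eq:claim} holds because $\mathcal E(0,tL)=0$.

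Suppose $k<u$. As we saw in the proof of Theorem~\ref{thm:A}, we may restrict to $n\le C_4L$, for a large constant $C_4$. Set
\[
\Upsilon=1+\max_{n\le C_4L}\Big(|\Xi_n|+\sum_i|y_i(n)-n\chi^u_i|\Big),
\]
which is $O(\sqrt L)$ in probability. Replacing $y_i(n)$ by $n\chi^u_i$ shows that
\[
\mathcal E(n,tL)\ge c\dist(n,tLI^u)-\Upsilon .
\]
Let $n_0$ be the first time at which $y_{k+1}\ge tL$. The $y_i$ are ordered and have bounded increments, so $\mathcal E(n_0,tL)\le C$. It follows that $n_0$, and every maximizer of $\Xi_n-\mathcal E(n,tL)$, lie within $C\Upsilon$ of $tLI^u$.

Conversely, every point of $tLI^u$ lies within $C\Upsilon$ of an integer $n$ with $\mathcal E(n,tL)\le C$. If the length of $tLI^u$ is $O(\Upsilon)$, take $n_0$. If not, then $\gamma=0$, and $\mathcal E$ vanishes on $tLI^u$ except within $C\Upsilon$ of its endpoints.

So the left side of \eqref{eq:claim} is at most a constant plus the largest oscillation of $\Xi$ over a subinterval of $[0,C_4L]$ of length $C\Upsilon$. This is $o(\sqrt L)$ in probability, because $W^u$ is continuous. The claim is proved.

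The stable term is treated in the same way, since $\ell_p(x,-m)=-\ell_{d+1-p}(T^{-m}x,m)$. It remains to check the joint convergence. If $x$ is regular and $x'=T^{-N}x$, then for $m,n\le N$,
\begin{align*}
X_n(x)&=X_{N+n}(x')-X_N(x')+O(K),\\
X_m(T^{-m}x)&=X_N(x')-X_{N-m}(x')+O(K).
\end{align*}
The point $x'$ has law $\mu$. So the forward and backward processes converge jointly to the increments of a Brownian motion on the two sides of a fixed time, and these are independent.

Now take $L=-\log\eps$. The error in Theorem~\ref{thm:A} at $tL$ is at most $C(x)(1+L)^{1/4}$, uniformly in $t$. With \eqref{eq:claim} and the continuous mapping theorem, we obtain the announced limit for the process centered with $\delta^u+\delta^s$. Comparing with \eqref{eq:lln} gives $\delta=\delta^u+\delta^s$. Under the last hypothesis of the theorem, each of the two terms either vanishes or has $I^*$ reduced to a point, so their sum is a multiple of a Wiener process.
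\end{proof}

\section{The variance}\label{sec:var}

\subsection{Non-degeneracy}\label{sec:nondeg}

We prove Theorem~\ref{thm:B}(ii). If $\lambda_p=\lambda_{p+1}$, then $B_p-B_{p+1}$ is centered and non-negative, so it vanishes. Let $\CP$ consist of $d$ and of the indices $p<d$ with $\lambda_p>\lambda_{p+1}$. We have to exclude a non-trivial relation
\begin{equation}\label{eq:rel}
\sum_{p\in\CP}\theta_p(B_1+\dots+B_p)=0 .
\end{equation}

Call a periodic orbit $O$ \emph{$\CP$-split} if its own exponents satisfy $\lambda_p(O)>\lambda_{p+1}(O)$ for all $p\in\CP\setminus\{d\}$. Let $\xi(O)\in\R^\CP$ have coordinates $\lambda_1(O)+\dots+\lambda_p(O)$.

\begin{lemma}\label{lem:per}
For almost every $\om$ and every $\CP$, the vectors $\xi(O)$ of any $\#\CP+1$ distinct $\CP$-split periodic orbits in $\Lambda_\om$ are affinely independent.
\end{lemma}

\begin{proof}
There are countably many choices of periodic orbits of $\Lambda$, so fix one. For each orbit, select a bump of high level which meets one of its points and no other point of the chosen orbits. Freeze the other coefficients. The vectors $\xi(O)$ are then independent.

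Use the coordinates $(w,\Theta)$ of Lemma~\ref{lem:wegner}. The orbit depends only on $w$. For fixed $w$, the derivative of the return map is an affine surjective function of $\Theta$. On the open set of split matrices $\xi$ is a submersion, as one sees by scaling the spectral subspaces separately. So on the event that $O$ is split, the law of $\xi(O)$ is absolutely continuous. The lemma follows.
\end{proof}

For $p\in\CP$, let $E_p(x)$ be the sum of the Oseledets spaces of $\lambda_1,\dots,\lambda_p$. Set $g_p=\log|\det DT|_{E_p}|$ and $g=\sum\theta_pg_p$. These functions are bounded, but only measurable.

\begin{lemma}\label{lem:cob}
If \eqref{eq:rel} holds, then $g^\circ=f\circ T-f$ for some $f\in L^2(\mu)$.
\end{lemma}

\begin{proof}
Let $p\in\CP\setminus\{d\}$. Let $E^n_p(x)$ be the span of the $p$ longest axes of the image of the unit ball under $D_{T^{-n}x}T^n$. As in the proof of the Oseledets theorem, $E_p^n\to E_p$ almost everywhere, and
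\[
\dist(E_p^n,E_p^{n+1})\le C\exp\big(-(\ell_p-\ell_{p+1})(T^{-n}x,n)\big).
\]
By \eqref{eq:moments}, outside a set of measure $O(n^{-6})$, the gap $\ell_p-\ell_{p+1}$ is at least $cn'$ at every time $n'\ge n$. There, $E_p$ is exponentially close to $E_p^n$, and $E_p^n$ is determined up to $e^{-n}$ by the coordinates in $[-Cn,Cn]$.

Hence $g$ is within $O(n^{-3})$, in $L^2$, of a uniformly bounded function of the coordinates in $[-n,n]$. With \eqref{eq:mix} we get
\[
\sum_{k\ge0}\big(\|E(g^\circ|\CF_{-k})\|_2+\|g-E(g|\CF_k)\|_2\big)<\infty .
\]
Under this condition, Gordin's theorem \cite{Gor69} gives $g^\circ=g'+f\circ T-f$ in $L^2$, where the $g'\circ T^i$ are martingale differences. So $S_ng^\circ/\sqrt n$ is asymptotically Gaussian with variance $\|g'\|_2^2$.

On the other hand, $\ell_1+\dots+\ell_p-S_ng_p$ is non-negative, and by \eqref{eq:moments} its mean is $O(n^{1/4})$. So \eqref{eq:rel} implies that $S_ng^\circ/\sqrt n\to0$ in probability. Therefore $g'=0$.
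\end{proof}

Since $g$ need not be continuous, the Liv\v{s}ic theorem does not apply. The next lemma replaces it. Together with Lemmas~\ref{lem:per} and~\ref{lem:cob} it excludes \eqref{eq:rel}, and so completes the proof of Theorem~\ref{thm:B}.

\begin{lemma}
If $g^\circ=f\circ T-f$ with $f\in L^2(\mu)$, then $\theta\cdot\xi(O)$ takes the same value on infinitely many $\CP$-split periodic orbits.
\end{lemma}

\begin{proof}
We work on $\Sigma$, where we trivialize the tangent bundle by Lipschitz orthonormal frames. Let $\epsilon>0$ be small. The Oseledets--Pesin reduction \cite[Supplement]{KH95} provides tempered measurable matrices $\mathsf P(y)$ such that $\mathsf P(Ty)^{-1}D_yT\,\mathsf P(y)$ is block diagonal, the block of an exponent $\lambda$ having its singular values in $[e^{\lambda-\epsilon},e^{\lambda+\epsilon}]$. Take a compact set of positive measure on which $\mathsf P$ is continuous and $\|\mathsf P(T^ky)^{\pm1}\|\le Ce^{\epsilon|k|}$ for all $k$. Let $U$ be its intersection with a cylinder on $[-l,l]$, with $l$ large and $\mu(U)>0$.

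\emph{Chains.} A chain is a bi-infinite concatenation $(y^{(k)})$ of at least two orbit segments, each of which starts and ends in $U$, or is infinite on one side and has its other end in $U$. It is shadowed by the point $z\in\Sigma$ with $z_k=y^{(k)}_0$. If $e_k$ is the distance from $k$ to the nearest junction, then
\[
\dist(T^kz,y^{(k)})\le Ce^{-c(l+e_k)},\qquad\|\mathsf P(y^{(k)})^{\pm1}\|\le Ce^{\epsilon e_k},
\]
where $c$ does not depend on $\epsilon$. So for $\epsilon$ small and $l$ large, the matrices
\[
\hat A_k=\mathsf P(y^{(k+1)})^{-1}\,D_{T^kz}T\ \mathsf P(y^{(k)})
\]
are as close as we wish to the block diagonal ones. For $p\in\CP$, they act as uniform contractions on the set of $p$-planes of slope at most $1$ over $\R^p\times\{0\}$. Hence there is a unique invariant sequence of such planes. Let $\tilde E_p(k)$ be the corresponding planes at $T^kz$, and set
\[
\tilde g(k)=\sum_{p\in\CP}\theta_p\log|\det DT|_{\tilde E_p(k)}| .
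\]
We record three properties.

(a) If $z$ is $\mu$-typical, then $\tilde g(k)=g(T^kz)$. Indeed, the vectors of $\tilde E_p$ contract in the past at a rate at least $\lambda_p-3\epsilon>\lambda_{p+1}$, so $\tilde E_p=E_p$.

(b) If the chain is periodic, then the orbit $O$ of $z$ is $\CP$-split, and the average of $\tilde g$ is $\theta\cdot\xi(O)$. Indeed, the exponents on $\tilde E_p$ are at least $\lambda_p-2\epsilon$, and the complementary cones give an invariant complement with exponents at most $\lambda_{p+1}+2\epsilon$.

(c) Suppose that two chains coincide on an interval, possibly infinite, whose endpoints are junctions. Then the sum over this interval of the absolute difference of their functions $\tilde g$ is at most $C$. Indeed, at distance $e$ from the endpoints, the two matrices $\hat A_k$ differ by $Ce^{-ce}$. By contraction so do the invariant planes, with a rate $c$ independent of $\epsilon$. Returning to the original coordinates only costs a factor $Ce^{2\epsilon e}$.

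\emph{Comparison of two periodic orbits.} Take two segments from $U$ to $U$. Repeating each of them gives periodic orbits $O$ and $O'$. Let $n$ be a common multiple of their lengths. For $y\in U$, cut the orbit of $y$ at time $0$ and insert copies of the first segment, of total length $n$. Let $z(y)$ shadow this chain, and define $z'(y)$ in the same way with the second segment.

By the Gibbs property, the images of $\mu|_U$ under $z$ and $z'$ are at most $C_n\mu$. So (a), (b) and (c) give, for almost every $y\in U$ and all $k\ge0$,
\[
\sum_{i=-k}^{n+k-1}\big(g(T^iz)-g(T^iz')\big)=n\,\theta\cdot\big(\xi(O)-\xi(O')\big)+O(1),
\]
uniformly in $n$ and $k$. The left side equals
\[
f(T^{n+k}z)-f(T^{n+k}z')-f(T^{-k}z)+f(T^{-k}z').
\]
The sequences $z$ and $z'$ agree outside $[0,n)$. Approximating $f$ in $L^2(\mu)$ by continuous functions, we see that this expression tends to $0$ in $L^2(\mu|_U)$ as $k\to\infty$. Letting then $n\to\infty$ gives $\theta\cdot\xi(O)=\theta\cdot\xi(O')$.

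Finally, the successive returns to $U$ of a typical point produce infinitely many periodic orbits of $\Sigma$, hence of $\Lambda_\om$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:typical}]
Fix $1\le k<u$, and consider $\Gamma=h-\chi^u_1-\dots-\chi^u_k$ as a function of $\psi$. It vanishes exactly when $\delta^u=k$. Set $f_J=2^{-J}(y_1+\dots+y_k)(2^J)$, a Lipschitz function on $\Lambda_\om$. By \eqref{eq:mean}, $h-\int f_J\,d\mu$ converges to $\Gamma$ locally uniformly in $\psi$. So $\Gamma$ is continuous. We show that $\sigma_u=0$ at every interior point of $\{\Gamma=0\}$. The same will hold on the stable side. The limit then has the form $\sigma W$ outside the boundaries of finitely many closed sets, which proves the corollary.

For H\"older functions set $\langle g,g'\rangle=\sum_{i\in\Z}\mathrm{Cov}_\mu(g,g'\circ T^i)$, and let $|\cdot|_\mu$ be the associated seminorm. Apply \eqref{eq:approx} at the points $T^ix$, $0\le i<2^J$, and average. This shows that $(f_J)$ is Cauchy for $|\cdot|_\mu$, locally uniformly in the potential. It also shows that $|\varphi+f_J|_\mu\to\sigma_u$ at any potential $\varphi$ where $\Gamma=0$.

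Along a line $\varphi+\beta\psi$, the derivative of $h-\int f_J\,d\mu$ is $-\langle\varphi+\beta\psi+f_J,\psi\rangle$ (see \cite{PP90}). These derivatives converge locally uniformly in $\beta$. So if $\Gamma$ vanishes near $\varphi$, then $\lim_J\langle\varphi+f_J,\psi\rangle=0$ for every smooth $\psi$. By mollification, smooth functions are dense among H\"older functions for $|\cdot|_\mu$. We may therefore take $\psi=\varphi+f_{J'}$. Letting $J'\to\infty$ gives $\sigma_u=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:srb}]
Here $\varphi=-\log|\det DT_\om|_{E^u}|$ has zero pressure, so $\delta^u=u$ and $\sigma_u=0$. We have $S_n\varphi=-(\ell_1+\dots+\ell_u)+O(1)$. Hence, if $\delta^s=k+\gamma$, then $\sigma_s^2$ is the variance at time $1$ of
\[
B_1+\dots+B_{u+k}+\gamma B_{u+k+1}.
\]
The coefficients are non-negative and not all zero, so Theorem~\ref{thm:B}(ii) gives $\sigma_s>0$. This excludes $\delta^s=s$, and thus $\delta<d$. If $\delta$ is not an integer, then $I^s$ is a single positive point.

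In a $C^1$ neighborhood of a volume preserving Anosov diffeomorphism, every ergodic measure satisfies $|\lambda_1+\dots+\lambda_d|<|\lambda_d|$. For the SRB measure this gives $h=\lambda_1+\dots+\lambda_u>\chi_1^s+\dots+\chi^s_{s-1}$. So $d-1<\delta<d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fail}]
Let $e^{\kappa_2}>e^{\kappa_1}>1$ be the expanding eigenvalues, and use a flat metric. For small $\eta$, the unstable bundle of $T_\om$ has a dominated splitting into two H\"older line bundles. Let $g$ be the logarithm of the expansion along the weaker one. It is uniformly close to $\kappa_1$, and $y_1(n)=S_ng+O(1)$.

Let $\psi$ be a smooth function whose only maximum is at a fixed point. Along the family of potentials $\beta\psi$, the quantity $h-\int g\,d\mu$ is continuous. It is positive at $\beta=0$, where $h=\kappa_1+\kappa_2$. It is negative for large $\beta$, since $\mu$ tends to a Dirac mass and entropy is upper semi-continuous. So it vanishes for some $\beta$. For this potential $\delta^u=1$, and $I^u=[\tau_1,\tau_2]$ with $0<\tau_1<\tau_2$.

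We have $\Xi_n=S_n(\varphi+g)+O(1)$. If $\sigma_u$ were $0$, then $\varphi+g$ would be a coboundary, and $-g$ would have zero pressure. But its pressure is at least $\kappa_1+\kappa_2-\max g>0$. So $\sigma_u>0$.

By the reflection principle, the limit of $\CN_\eps(1)$ has the law of $Y+\sigma_u\sqrt{\tau_2-\tau_1}\,|Y'|$, where $Y$ and $Y'$ are independent non-degenerate centered Gaussian variables. This law has a non-zero third cumulant, has no atom, and gives mass less than $\frac12$ to $(-\infty,0]$.
\end{proof}

\section{Remarks and open questions}\label{sec:open}

\subsection{The exceptional set}

The null set in the Main Theorem is common to all smooth potentials, but it may depend on $\varphi_0$. We do not know whether a single null set works for all H\"older potentials: that family is too large for Lemma~\ref{lem:net}.

Our proof also gives no criterion for deciding whether a given diffeomorphism is exceptional. It would be interesting to obtain Theorem~\ref{thm:A} under an explicit non-integrability condition, like the one in \cite{LPTX26}.

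\subsection{SRB measures of integer dimension}

The Main Theorem gives the limit for the SRB measure in all cases, and by Corollary~\ref{cor:srb} this limit is almost surely non-degenerate. Far from the conservative case, however, we have not shown that an integer dimension has probability zero. The difficulty is that, without domination, we have no control on the differentiability of the exponents in $\om$.

\begin{conjecture}
If $\Lambda$ is an attractor, then for almost every $\om$ the dimension of the SRB measure of $T_\om$ is not an integer.
\end{conjecture}

\end{document}
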